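\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\pd}{\partial}
\newcommand{\dt}{\partial_t}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}

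\begin{document}

\title[An arithmetic criterion for electron and Hall MHD]
{An arithmetic criterion for well-posedness of the electron and
Hall MHD equations on the three-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the electron MHD equation without resistivity on $\T^3$, near a
uniform magnetic field $\om$ or any of its volume-preserving deformations.
We show that the Cauchy problem is locally well-posed for smooth fields with
mean $\om$ if and only if $\om$ is Diophantine.
For Diophantine $\om$, we straighten the field lines and recover the lost
spatial derivative from a time derivative.
For every other $\om$, a wave packet argument and Baire's theorem give smooth
data, arbitrarily close to the reference field, with no local solution in
$H^{5/2}$.
The same criterion holds for the ideal Hall-MHD system.
\end{abstract}

\maketitle
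\tableofcontents

\section{Introduction}

This paper concerns the electron magnetohydrodynamic (MHD) equation
\begin{equation}\label{EMHD}
\left\{
\begin{aligned}
&\dt B+\curl(\curl B\times B)=0,\qquad \dv B=0,\\
&B|_{t=0}=B_0,
\end{aligned}
\right.
\end{equation}
for a magnetic field $B:[0,T]\times\T^3\to\R^3$, where $\T^3=\R^3/\Z^3$.
We also treat the ideal Hall-MHD system
\begin{equation}\label{Hall}
\left\{
\begin{aligned}
&\dt v+v\cdot\nabla v+\nabla p=\curl B\times B, &&\dv v=0,\\
&\dt B=\curl\big((v-\curl B)\times B\big), &&\dv B=0,
\end{aligned}
\right.
\end{equation}
in which the ion velocity $v$ is retained.
Neither model contains resistivity.
The mean of $B$ is conserved, so we fix $\om\in\R^3$ and work in
\[
\cX_\om:=\Big\{B\in C^\infty(\T^3;\R^3)\ \Big|\ \dv B=0,\
\int_{\T^3}B\,dx=\om\Big\}
\]
with the $C^\infty$ topology.

The Hall term $\curl(\curl B\times B)$ conserves energy, but it loses one
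derivative in estimates of higher order.
Resistivity compensates for this loss.
See Chae, Degond, and Liu \cite{CDL14}, and see \cite{CWW15} for fractional
diffusion.
Without resistivity, Chae and Weng \cite{CW16} showed that solutions from
certain axisymmetric data either fail to exist or become singular in finite
time.
Jeong and Oh \cite{JO22} then proved ill-posedness near degenerate planar
stationary fields.
On $\T^3$ they obtained unboundedness of the solution map in Sobolev spaces of
high order, and on domains with an unbounded direction they obtained
non-existence.
They treated compactly supported data on $\R^3$ in \cite{JO24}.

In the positive direction, Jeong and Oh \cite{JO25} proved that \eqref{EMHD}
is locally well-posed on $\R^3$ for non-vanishing, non-trapping perturbations
of a uniform field.
Their proof relies on local smoothing, which requires waves to escape to
infinity and is unavailable on a torus.
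To our knowledge, it was not known whether \eqref{EMHD} or \eqref{Hall} is
well-posed on $\T^3$ near any uniform field, nor whether there are smooth
periodic data without a local solution.

Our purpose is to answer both questions.
The answer depends on the arithmetic of $\om$.
We call $\om$ \emph{Diophantine} if there are $\gamma,\tau>0$ such that
\begin{equation}\label{Dio}
|\om\cdot k|\ge\gamma|k|^{-\tau}\qquad\text{for all }k\in\Z^3\setminus\{0\}.
\end{equation}
Almost every $\om$ is Diophantine, and the other vectors form a dense set.

The following heuristic explains why the field lines matter.
Linear waves of \eqref{EMHD} have the dispersion relation
$\pm(B\cdot\xi)|\xi|$.
A wave with $B\cdot\xi=0$ follows a field line with speed proportional to
$|\xi|$, and its frequency is transported by the linearized flow of $B$.
If this flow stretches covectors without bound, then high Sobolev norms grow by
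an arbitrary factor in an arbitrarily short time.
Boundedness of the stretching thus plays the role of Mizohata's condition
\cite{Mi85} for Schr\"odinger equations.
It holds when $B$ is conjugate to a constant field.

Let $\cG$ be the group of smooth volume-preserving diffeomorphisms of $\T^3$
of the form $\Phi(x)=x+\varphi(x)$ with $\varphi$ periodic.
The \emph{straight} fields with mean $\om$ are the elements of
\[
\cS_\om:=\big\{(\om\cdot\nabla\Phi)\circ\Phi^{-1}\ \big|\ \Phi\in\cG\big\}
\subset\cX_\om .
\]
This set contains the uniform field $\om$.
No smallness is imposed on $\varphi$.

\begin{definition}\label{def:sol}
A \emph{solution} to \eqref{EMHD} on $[0,T]$ is a field
\[
B\in L^\infty([0,T];H^{5/2}(\T^3))\cap C([0,T];L^2(\T^3))
\]
with $B(0)=B_0$ that satisfies the equations in the sense of distributions.
\end{definition}

For a solution, $\curl B\times B$ is bounded in $H^{3/2}$.
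Hence $B$ is Lipschitz in time with values in $L^2$, and its $H^{5/2}$ bound
holds at every time.

\begin{definition}\label{def:wp}
We say that \eqref{EMHD} is \emph{locally well-posed near $B^*\in\cX_\om$} if
there are $T>0$ and a neighborhood $U$ of $B^*$ in $\cX_\om$ with the following
properties.
Every $B_0\in U$ has exactly one solution on $[0,T]$, this solution is smooth,
and the solution map $U\to C^\infty([0,T]\times\T^3)$ is continuous.
\end{definition}

Our main result reads as follows.

\begin{theorem}\label{thm:main}
For $\om\in\R^3$ and $B^*\in\cS_\om$, the three statements below are
equivalent.
\begin{enumerate}
\item[(i)] \eqref{EMHD} is locally well-posed near $B^*$.
\item[(ii)] Every datum in some neighborhood of $B^*$ in $\cX_\om$ has a
solution on some time interval, which may depend on the datum.
\item[(iii)] $\om$ is Diophantine.
\end{enumerate}
In particular, if $\om$ is not Diophantine, then $B^*$ is a limit in
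$\cX_\om$ of data that have no solution on $[0,T]$ for any $T>0$.
\end{theorem}

For \eqref{Hall}, a Galilean transformation allows us to take $v$ of mean
zero.
We apply Definitions \ref{def:sol} and \ref{def:wp} to the pair $(v,B)$, with
data in $\cX_0\times\cX_\om$.

\begin{theorem}\label{thm:Hall}
Let $\om\in\R^3$, $B^*\in\cS_\om$, and $v^*\in\cX_0$.
The conclusions of Theorem \ref{thm:main} hold for \eqref{Hall} near
$(v^*,B^*)$ in $\cX_0\times\cX_\om$.
\end{theorem}

The straight fields themselves have smooth local solutions for every $\om$;
see Proposition \ref{prop:exist}.
The arithmetic condition decides whether all nearby fields do.
It is essential to fix the mean.
Indeed, rational vectors are dense, so Theorem \ref{thm:main} shows that every
straight field is a limit of data without solutions when the mean is allowed
to vary.

Let us describe the proof of (iii)$\implies$(i).
By the theorem of Arnold and Moser \cite{Ar61,Mo66} on vector fields on tori,
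all fields near $B^*$ are straight.
Since $B$ is transported by the velocity $-\curl B$, it remains straight.
In the corresponding Lagrangian coordinates, the linearized equation is
\[
\dt b+(\om\cdot\nabla)\curl(Gb)=0,\qquad\dv b=0,
\]
with a positive definite matrix $G(t,x)$.
When we differentiate this equation, each commutator that loses a derivative
contains the constant vector field $\om\cdot\nabla$.
The equation and an elliptic estimate bound $(\om\cdot\nabla)\nabla b$ by
$\dt b$ and $\nabla b$.
The energy estimate therefore closes if a time derivative is counted as
\emph{one} spatial derivative, although the equation is of second order.
We conclude by the Nash--Moser theorem, which we apply to functions vanishing
to infinite order at $t=0$, in the spirit of Hamilton \cite{Ha82b}.
For earlier uses of Lagrangian coordinates and of \eqref{Dio} in MHD without
the Hall term, see \cite{LXZ15} and \cite{CZZ22}, respectively.

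For (ii)$\implies$(iii), we follow the strategy that Kondo and Okamoto
\cite{KO26} introduced for semilinear Schr\"odinger equations on the line.
The data whose solutions exist for a given time with a given bound form a
closed set.
Testing the equation against an adjoint wave packet on a very short time
interval shows that this set is nowhere dense, and Baire's theorem yields
non-existence.
This avoids superposing infinitely many unstable perturbations that are far
apart, for which there is no room on a torus.

The price is that a wave packet is needed at each point of a dense set of
data, and these data are neither stationary nor symmetric.
Our packets concentrate on a ribbon of closed field lines across which the
field is sheared.
Their mechanism is that of the degenerating wave packets of \cite{JO22}, and
the testing argument is a form of the generalized energy identity used there.
The new step is an averaging along the closed field lines, which removes the
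need for symmetry.
We follow a packet until its frequency has grown by an arbitrary power.
This gives non-existence in $H^{5/2}$ for $C^\infty$ data.

\begin{remark}
The well-posedness statements are in $C^\infty$.
We do not claim that a solution stays in the Sobolev space $H^s$ of its datum
when the datum has finite regularity.
We also do not treat \eqref{Hall} with viscosity.
\end{remark}

Section \ref{sec:prel} contains the tools used in both halves of the proof.
Section \ref{sec:dio} translates \eqref{Dio} into a property of field lines.
Sections \ref{sec:wp} and \ref{sec:non} are devoted to well-posedness and
non-existence for \eqref{EMHD}.
Theorem \ref{thm:Hall} is proved in Appendix \ref{app}.

\subsection{Notation}
The operators $\nabla$, $\curl$, $\dv$, and the Jacobian $D$ act in the spatial
variables.
We put $Q_T=[0,T]\times\T^3$.
The norm of $C^m(Q_T)$ is $|\cdot|_m$, and that of the space-time Sobolev space
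$H^m(Q_t)$ is $\|\cdot\|_{m,t}$.
A smooth function on $Q_T$ is \emph{flat} if all its derivatives vanish at
$t=0$.
The space of flat $\R^3$-valued functions is denoted by $\cF$.
The dot product of complex vectors is bilinear.
The relation $A\les B$ means $A\le CB$, and the dependence of $C$ is specified
where it matters.

\section{Preliminaries}\label{sec:prel}

For an orientation-preserving diffeomorphism $\Phi$, set
\[
\Phi_*V:=\frac{D\Phi\,V}{\det D\Phi}\circ\Phi^{-1},\qquad
\Phi^*h:=D\Phi^{T}(h\circ\Phi),\qquad
G:=\frac{D\Phi^TD\Phi}{\det D\Phi}.
\]
These are the transformation laws of two-forms and one-forms.
Hence
\begin{equation}\label{forms}
\begin{gathered}
\curl h=\Phi_*\curl\Phi^*h,\qquad
\int\Phi_*V\cdot h=\int V\cdot\Phi^*h,\qquad
\Phi^*\Phi_*V=GV,\\
\Phi^*\big(((D\Phi\,X)\circ\Phi^{-1})\times\Phi_*V\big)=X\times V .
\end{gathered}
\end{equation}
Suppose that $\Phi$ depends on a parameter $t$ and $\dt\Phi=u\circ\Phi$.
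If $V$ is divergence-free and independent of $t$, Cartan's formula gives
\begin{equation}\label{Cartan}
\begin{aligned}
\dt\Phi_*V&=\curl(u\times\Phi_*V),\\
\dt\Phi^*h&=\Phi^*\big(\dt h+\curl h\times u+\nabla(u\cdot h)\big).
\end{aligned}
\end{equation}
For $\Phi=x+\varphi$ with $\varphi$ periodic and $V\in\cX_\om$, we have
$\int\Phi_*V=\int(V+V\cdot\nabla\varphi)=\om$.
Thus $\Phi_*$ is a homeomorphism of $\cX_\om$, and
$\cS_\om=\{\Phi_*\om\mid\Phi\in\cG\}$.

Given $B_0\in\cX_\om$ and a smooth divergence-free field $u$ on $Q_T$ with flow
$\Theta_t$, we put
\begin{equation}\label{sharp}
B^\sharp(t):=(\Theta_t)_*B_0,\qquad r:=u+\curl B^\sharp .
\end{equation}
Then $\dt B^\sharp=\curl(u\times B^\sharp)$, and $B^\sharp$ solves
\eqref{EMHD} if $r=0$.

\begin{lemma}\label{lem:stab}
Let $B$ be a solution on $[0,T]$ with arbitrary datum, and let
$d:=B-B^\sharp$.
Then
\begin{equation}\label{deq}
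\dt d=\curl(u\times d)-\curl(\curl d\times B)-\curl(r\times B),
\end{equation}
and, with a constant depending only on $u$ and $T$,
\begin{equation}\label{stab}
\|d(t)\|_{L^2}\les\|d(0)\|_{L^2}
+\|B\|_{L^\infty_tH^1}\int_0^t\|r(t')\|_{C^1}\,dt'.
\end{equation}
In particular, a smooth solution is the only solution with its datum.
\end{lemma}

\begin{proof}
Equation \eqref{deq} follows from $-\curl B=u-r-\curl d$.
Pair it with $d$ in $L^2$.
The second term contributes $-\int(\curl d\times B)\cdot\curl d=0$, and the
first contributes $\int(d\cdot\nabla u)\cdot d$.
Gronwall's inequality gives \eqref{stab}.
For the last assertion, let $-u$ be the curl of the smooth solution.
Then $B^\sharp$ is that solution and $r=0$.
\end{proof}

The formal Taylor coefficients of a solution are given by
\[
B_{j+1}:=-\sum_{i=0}^j\binom ji\curl(\curl B_i\times B_{j-i}),\qquad j\ge0.
\]
We say that a smooth divergence-free $u$ is \emph{adapted} to $B_0$ if
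$\dt^ju|_{t=0}=-\curl B_j$ for all $j\ge0$.

\begin{lemma}\label{lem:Borel}
If $u$ is adapted to $B_0$, then $r$ in \eqref{sharp} is flat.
For every $T>0$ and every compact set $\mathcal K\subset\cX_\om$, there is a
continuous map $\mathcal K\ni B_0\mapsto u[B_0]\in C^\infty(Q_T)$ such that
$u[B_0]$ is adapted to $B_0$.
\end{lemma}

\begin{proof}
By induction, $\dt B^\sharp=\curl(u\times B^\sharp)$ implies
$\dt^jB^\sharp(0)=B_j$.
This proves the first assertion.
For the second, fix $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$ and set
\[
u[B_0]:=-\sum_{j\ge0}\chi(t/\tau_j)\frac{t^j}{j!}\curl B_j .
\]
Each $B_j$ is a continuous function of $B_0$.
We can therefore choose $\tau_j>0$, for $j\ge1$, so that the $j$th term has
$C^{j-1}$ norm at most $2^{-j}$ for all $B_0\in\mathcal K$.
We take $\tau_0=1$.
\end{proof}

We use the terminology of tame spaces and smooth tame maps from \cite{Ha82}.
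The spaces $C^\infty(\T^3)$ and $C^\infty(Q_T)$ are tame, with the $C^m$ norms
or, equivalently, the $H^m$ norms.
So is $\cF$, since extension across $t=T$ and a cutoff make it a tame direct
summand of the space of functions that are flat at both ends of
$[0,T+1]\times\T^3$.
Nonlinear differential operators, composition, and inversion of
diffeomorphisms are smooth tame maps \cite[II.1.3, II.2.2, II.2.3]{Ha82}.
If a smooth tame family of linear isomorphisms has a continuous and tame family
of inverses, then the family of inverses is smooth tame
\cite[Theorem II.3.1.1]{Ha82}.

\begin{theorem}[{\cite[Theorem III.3.3.1]{Ha82}}]\label{thm:NM}
Let $A(p,\psi)$ be a smooth tame map from an open subset of a product of two
tame spaces to a tame space, and let $A(p_0,\psi_0)=0$.
Assume that there are smooth tame maps $V(p,\psi)h$, linear in $h$, and
$Q(p,\psi)\{k,h\}$, bilinear in $(k,h)$, such that
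\[
\pd_\psi A(p,\psi)\,V(p,\psi)h=h+Q(p,\psi)\{A(p,\psi),h\}.
\]
Then there is a smooth tame map $p\mapsto\psi(p)$, defined near $p_0$, with
$A(p,\psi(p))=0$.
\end{theorem}

Finally, the interpolation inequalities for the $C^m$ and $H^m$ norms give
\begin{equation}\label{interp}
\sum_{l=0}^m|a|_{m+2-l}\|b\|_{l,t}
\les|a|_2\|b\|_{m,t}+|a|_{m+2}\|b\|_{0,t}
\end{equation}
for $a\in C^\infty(Q_T)$ and $b\in\cF$.
The constant is independent of $t\in(0,T]$, because $b$ extends by zero to
negative times.

\section{Characterization of the Diophantine condition}\label{sec:dio}

\begin{definition}\label{def:ribbon}
A field $B\in\cX_\om$ has a \emph{sheared ribbon} if there are $a>0$ and a
smooth embedding $\Psi_0:(\R/\Z)\times(-a,a)^2\to\T^3$ with $\det D\Psi_0=1$
such that $B=(\Psi_0)_*V$ on its image, where
\begin{equation}\label{ribbon}
V(\theta,\eta,z)=(\kappa+\mu_1z,\ \mu_2z,\ 0)+z^2\widetilde V(\theta,\eta,z).
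\end{equation}
Here $\widetilde V$ is smooth, and $\kappa,\mu_1,\mu_2$ are real constants with
$\kappa\mu_2\ne0$.
We denote by $\cR_\om$ the set of such fields and by $\overline{\cR_\om}$ its
closure in $\cX_\om$.
\end{definition}

The surface $\{z=0\}$ consists of closed field lines, and $\mu_2$ measures the
shear across it.

\begin{proposition}\label{prop:dio}
Let $B^*\in\cS_\om$.
\begin{enumerate}
\item[(i)] If $\om$ is Diophantine, there are a neighborhood $U$ of $B^*$ in
$\cX_\om$ and a continuous map $U\ni B_0\mapsto\Phi_0\in\cG$ such that
$B_0=(\Phi_0)_*\om$.
\item[(ii)] If $\om$ is not Diophantine, then $B^*\in\overline{\cR_\om}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $\cG$ acts on $\cX_\om$ by homeomorphisms and preserves $\cR_\om$.
We may therefore assume that $B^*=\om$.

(i) This is the theorem of Arnold and Moser, together with the observation that
no correction of the frequency is needed for divergence-free fields.
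We include the short proof.
For $B_0\in C^\infty(\T^3;\R^3)$, $\mu\in\R^3$, and $\Phi=x+\varphi$ close to
the identity in $C^1$, put
\[
A(B_0;\varphi,\mu):=\om\cdot\nabla\Phi-(B_0+\mu)\circ\Phi .
\]
Then $A(\om;0,0)=0$.
The derivative of $A$ with respect to $(\varphi,\mu)$ in the direction
$(D\Phi\,X,\mu')$ is
\[
D\Phi\,(\om\cdot\nabla X)-\mu'+(DA)X .
\]
Given $h$, there is a unique $\mu'$ for which $D\Phi^{-1}(h+\mu')$ has mean
zero.
By \eqref{Dio}, the operator $(\om\cdot\nabla)^{-1}$ is tame on functions of
mean zero.
We set $X=(\om\cdot\nabla)^{-1}D\Phi^{-1}(h+\mu')$.
Theorem \ref{thm:NM} applies, with the quadratic error $(DA)X$.
It gives $(\Phi,\mu)$, continuous in $B_0$, such that
$\om\cdot\nabla\Phi=(B_0+\mu)\circ\Phi$.

Now let $B_0\in\cX_\om$.
Then $\om\cdot\nabla\log\det D\Phi=(\dv B_0)\circ\Phi=0$.
Hence $\det D\Phi$ is constant, and so it equals $1$.
Integrating the conjugacy relation gives $\om=\om+\mu$.
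Thus $\mu=0$ and $B_0=\Phi_*\om$.

(ii) Fix $N\in\mathbb N$ and $0<\eps<1$.
Since \eqref{Dio} fails, there is $k\in\Z^3\setminus\{0\}$ with
\[
|\om\cdot k|\le\eps^{N+2}|k|^{-(N+1)^2}.
\]
Choose $j$ with $k_j\ne0$, and let $q=\lceil|k|^{N+1}/\eps\rceil$.
The pigeonhole principle in the other two coordinates gives
$l\in\Z^3\setminus\{0\}$ with
\[
l_j=0,\qquad|l|\le2q,\qquad|\om\cdot l|\le2|\om|/q .
\]
The vector $\nu:=k\times l$ is a nonzero integer vector.
We decompose $\om=\om'+v_1+v_2$, where $\om'$ is parallel to $\nu$ and
\[
v_1=(\om\cdot l)\frac{\nu\times k}{|\nu|^2},\qquad
v_2=(\om\cdot k)\frac{l\times\nu}{|\nu|^2}.
\]
Then $v_1\cdot k=v_2\cdot l=0$, and
\begin{equation}\label{small}
|v_1||k|^N+|v_2||l|^N
\le|\om\cdot l||k|^{N+1}+|\om\cdot k||l|^{N+1}
\le(2|\om|+4^{N+1})\eps .
\end{equation}
If $\om'=0$, we move a small multiple of $\nu$ from $v_1$ to $\om'$.
We may thus assume that $\om'\ne0$, at the cost of another $\eps$ in
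\eqref{small}.

Fix a smooth $1$-periodic function $\phi$ with mean $1$ that vanishes near $0$,
and put
\[
B^1:=\om'+v_1\phi(k\cdot x)+v_2\phi(l\cdot x).
\]
Then $B^1\in\cX_\om$ and $\|B^1-\om\|_{C^N}\le C(N,\om)\eps$.
Moreover, $B^1=\om'$ near the closed line through $0$ with direction $\nu$.

Write $\om'=\kappa\nu_0$ with $\nu_0\in\Z^3$ primitive, and choose
$\nu_1,\nu_2$ with $\det(\nu_0,\nu_1,\nu_2)=1$.
For small $a$, the map $\Psi_0=\theta\nu_0+\eta\nu_1+z\nu_2$ is an embedding,
and $B^1=(\Psi_0)_*(\kappa,0,0)$ on its image.
Let $\chi\in C_c^\infty((-a,a)^2)$ equal $1$ near $0$.
For $\mu_2\ne0$, the field
\[
B^1+\mu_2(\Psi_0)_*\curl\big(\tfrac12z^2\chi(\eta,z),0,0\big)
\]
belongs to $\cX_\om$ and equals $(\Psi_0)_*(\kappa,\mu_2z,0)$ near
$\eta=z=0$.
It therefore belongs to $\cR_\om$.
Since $\mu_2$, $\eps$, and $N$ are arbitrary, $\om\in\overline{\cR_\om}$.
\end{proof}

\section{Well-posedness}\label{sec:wp}

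Until Theorem \ref{thm:suff}, the vector $\om$ is arbitrary.

\subsection{The linearized equation}

Put
\[
D_\om X:=\curl(X\times\om)=\om\cdot\nabla X-\om\dv X .
\]
Let $\rho>0$ be a smooth function on $Q_T$, and let $G$ be a smooth symmetric
positive definite matrix function on $Q_T$.
We define
\[
Pb:=D_\om\big(\rho\curl(Gb)\big),\qquad
\cL X:=\dt X+\rho\curl(GD_\om X),
\]
and $C_m:=1+|(\rho,G)|_{m+4}$.
In this subsection, constants depend on $m$, $T$, $\om$, an upper bound for
$C_0$, and positive lower bounds for $\rho$ and $G$.

\begin{proposition}\label{prop:lin}
For every divergence-free $F\in\cF$, there is a unique $b\in\cF$ with
$\dt b+Pb=F$.
It is divergence-free, and for $m\ge0$ and $t\le T$,
\begin{equation}\label{tame}
\|b\|_{m,t}^2\les\int_0^t\big(\|F\|_{m,t'}+C_m\|F\|_{0,t'}\big)^2dt'.
\end{equation}
\end{proposition}

\begin{proof}
We use two properties of $P$.
First, for every smooth $c$,
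\begin{equation}\label{skew}
\int Pc\cdot Gc\,dx=\int\rho\,(\curl(Gc)\times\om)\cdot\curl(Gc)\,dx=0 .
\end{equation}
Second, since $\dv(\rho\curl(Gb))=\nabla\rho\cdot\curl(Gb)$, we have
\begin{equation}\label{factor}
P=\sum_{j=1}^3a_j\pd_j(\om\cdot\nabla)+P_1,\qquad
a_jw:=\rho\,e_j\times Gw,
\end{equation}
where $P_1$ is a spatial operator of first order.
The coefficients in \eqref{factor} have $C^{m+2}$ norm $\les C_m$.

If $\xi\ne0$, $\xi\times Gw=0$, and $\xi\cdot w=0$, then $w\cdot Gw=0$ and so
$w=0$.
The system $(\sum_ja_j\pd_j,\dv)$ is therefore elliptic, and
\begin{equation}\label{ell}
\|\nabla w\|_{L^2}\les\Big\|\sum_ja_j\pd_jw\Big\|_{L^2}+\|w\|_{L^2}
\qquad\text{if }\dv w=0 .
\end{equation}

For $0<\eps\le1$, consider
\begin{equation}\label{reg}
\dt b+Pb-\eps\Delta b=F,\qquad b|_{t=0}=0 .
\end{equation}
The principal symbol of $P$ is real and skew with respect to $G$, so its
eigenvalues are purely imaginary.
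Hence \eqref{reg} is parabolic in the sense of Petrovskii and has a smooth
solution \cite[Chapter 9]{Fr64}.
This solution is flat because $F$ is flat.
It is divergence-free because $\dv b$ solves the heat equation with zero datum.

We estimate $b$ uniformly in $\eps$.
Below, $\pd^\alpha$ is a derivative in $(t,x)$, and we write
\[
N(t):=\|b\|_{m,t}+C_m\|b\|_{0,t}+\|F\|_{m,t}.
\]
We claim that
\begin{equation}\label{comm}
\|[\pd^\alpha,P]b\|_{0,t}\les N(t)+\eps\|\nabla b\|_{m,t}
\qquad\text{for }|\alpha|\le m .
\end{equation}
By \eqref{factor}, Leibniz's rule, and \eqref{interp}, all terms with at most
$m$ derivatives on $b$ are bounded by $N(t)$.
The remaining terms occur for $|\alpha|=m\ge1$ and have the form
\[
(\pd a_j)\,\pd_j(\om\cdot\nabla)c,\qquad c=\pd^{\alpha'}b,\quad|\alpha'|=m-1 .
\]
Applying $\pd^{\alpha'}$ to \eqref{reg} gives
\[
\sum_ja_j\pd_j(\om\cdot\nabla c)
=-\dt c-P_1c-[\pd^{\alpha'},P]b+\pd^{\alpha'}F+\eps\Delta c .
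\]
The first three terms on the right contain at most $m$ space-time derivatives
of $b$.
Thus the right-hand side is bounded in $L^2(Q_t)$ by the right-hand side of
\eqref{comm}.
Since $\dv(\om\cdot\nabla c)=0$, estimate \eqref{ell} proves the claim.

Now apply $\pd^\alpha$ to \eqref{reg}, multiply by $G\pd^\alpha b$, integrate
over $Q_t$, and sum over $|\alpha|\le m$.
There is no contribution from $t=0$, since $b$ is flat.
By \eqref{skew} and \eqref{comm},
\[
\sum_{|\alpha|\le m}\|\pd^\alpha b(t)\|_{L^2}^2+\eps\|\nabla b\|_{m,t}^2
\les N(t)^2+\eps\|\nabla b\|_{m,t}\|b\|_{m,t}.
\]
The last term is absorbed by Young's inequality.
The sum on the left equals $\frac d{dt}\|b\|_{m,t}^2$.
For $m=0$, Gronwall's inequality gives $\|b\|_{0,t}\les\|F\|_{0,t}$.
A second application then gives \eqref{tame}.

Letting $\eps\to0$ along a subsequence, we obtain a solution $b\in\cF$ that
satisfies \eqref{tame}.
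Uniqueness follows from \eqref{skew}.
\end{proof}

\begin{lemma}\label{lem:inv}
The operator $\cL$ is an isomorphism of $\cF$, and
$(\rho,G,h)\mapsto\cL^{-1}h$ is a smooth tame map.
\end{lemma}

\begin{proof}
If $\cL X=h$, then $b=D_\om X$ solves $\dt b+Pb=D_\om h$, and
\begin{equation}\label{Xb}
X=\int_0^t\big(h-\rho\curl(Gb)\big)\,dt'.
\end{equation}
Conversely, take $b$ from Proposition \ref{prop:lin} with $F=D_\om h$, and
define $X$ by \eqref{Xb}.
Then $\dt D_\om X=\dt b$, so $D_\om X=b$ and $\cL X=h$.
By \eqref{tame} and \eqref{interp},
\[
\|X\|_{m,T}\les\|h\|_{m+2,T}+C_{m+1}\|h\|_{1,T}.
\]
This is a tame estimate.
Together with the identity
$\cL^{-1}-\widetilde\cL^{-1}=\cL^{-1}(\widetilde\cL-\cL)\widetilde\cL^{-1}$,
it also gives continuity.
Hence \cite[Theorem II.3.1.1]{Ha82} applies.
\end{proof}

\subsection{Existence and continuous dependence}

Let $\cW$ be the set of maps $\Phi=x+\varphi(t,x)$ with
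$\varphi\in C^\infty(Q_T;\R^3)$ and $\det D\Phi>0$.
Each $\Phi(t)$ is a covering of degree one, hence a diffeomorphism.
For $\Phi\in\cW$, set
\[
\cE(\Phi):=\dt\Phi+(\curl\Phi_*\om)\circ\Phi,\qquad
r[\Phi]:=\cE(\Phi)\circ\Phi^{-1}.
\]
By \eqref{Cartan}, $\Phi_*\om$ solves \eqref{EMHD} on any time interval on
which $\cE(\Phi)=0$.
By \eqref{forms}, $\cE(\Phi)=\dt\Phi+\rho\,D\Phi\curl(G\om)$, where
$\rho=1/\det D\Phi$ and $G$ is as in Section \ref{sec:prel}.
Thus $\cE$ is a nonlinear differential operator.

\begin{lemma}\label{lem:pert}
Let $\overline\Phi\in\cW$.
There is a continuous map $(\Phi^\sharp,f)\mapsto\Phi\in\cW$, defined near
$(\overline\Phi,0)$ in $\cW\times\cF$, such that
\[
\Phi-\Phi^\sharp\in\cF,\qquad\cE(\Phi)=(r[\Phi^\sharp]+f)\circ\Phi .
\]
\end{lemma}

\begin{proof}
For $\psi\in\cF$ and $\Phi=\Phi^\sharp+\psi$, put
\[
A(\Phi^\sharp,f;\psi):=\cE(\Phi)-(r[\Phi^\sharp]+f)\circ\Phi .
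\]
This is a smooth tame map, and $A(\Phi^\sharp,0;0)=0$.
Its values are flat because $\psi$ and $f$ are flat.

We differentiate in $\psi$ in the direction $D\Phi\,X$, with $X\in\cF$.
By \eqref{Cartan} and \eqref{forms}, the variation of $\Phi_*\om$ is
$\Phi_*D_\om X$, and
\[
(\curl\Phi_*D_\om X)\circ\Phi=\rho\,D\Phi\curl(GD_\om X).
\]
Write $A=\dt\Phi+W\circ\Phi$ with $W=\curl\Phi_*\om-r[\Phi^\sharp]-f$.
Then $DA=\dt D\Phi+(DW\circ\Phi)D\Phi$, and therefore
\begin{equation}\label{dA}
\pd_\psi A\,(D\Phi\,X)=D\Phi\,\cL X+(DA)X .
\end{equation}
By Lemma \ref{lem:inv}, the hypotheses of Theorem \ref{thm:NM} hold with
\[
Vh=D\Phi\,\cL^{-1}(D\Phi^{-1}h),\qquad
Q\{k,h\}=(Dk)\,\cL^{-1}(D\Phi^{-1}h).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:exist}
Let $\Phi_0\in\cG$ and $B_0=(\Phi_0)_*\om$.
\begin{enumerate}
\item[(i)] The datum $B_0$ has a smooth solution on some interval $[0,T]$.
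\item[(ii)] Suppose that $B_0$ has a smooth solution $B$ on $[0,T]$ and that
$\Phi_0^n\to\Phi_0$ in $\cG$.
For large $n$, the datum $B_0^n=(\Phi_0^n)_*\om$ has a smooth solution $B^n$
on $[0,T]$, and $B^n\to B$ in $C^\infty(Q_T)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Take $u$ on $Q_1$ adapted to $B_0$, and put
$\Phi^\sharp=\Theta_t\circ\Phi_0$.
Then $r[\Phi^\sharp]$ is the flat field $r$ of \eqref{sharp}.
Let $\chi\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$.
By flatness, $f=-\chi(t/\tau)r$ tends to $0$ in $\cF$ as $\tau\to0$.
For small $\tau$, Lemma \ref{lem:pert} gives $\Phi$ with $\Phi(0)=\Phi_0$ and
$\cE(\Phi)=0$ on $[0,\tau]$.

(ii) Apply Lemma \ref{lem:Borel} to the compact set $\{B_0^n\}_n\cup\{B_0\}$,
and put
\[
u_n:=u[B_0^n]-u[B_0]-\curl B .
\]
Since $u[B_0]+\curl B$ is flat, $u_n$ is adapted to $B_0^n$.
Moreover, $u_n\to-\curl B$.
Let $\Theta^n$ and $\Theta$ be the flows of $u_n$ and $-\curl B$.
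Then $\Phi_n^\sharp:=\Theta^n\circ\Phi_0^n$ converges to
$\overline\Phi:=\Theta\circ\Phi_0$, and the flat fields $r[\Phi_n^\sharp]$
converge to $r[\overline\Phi]=0$.

Lemma \ref{lem:pert} with $f=-r[\Phi_n^\sharp]$ gives a convergent sequence
$\Phi_n\in\cW$ with $\cE(\Phi_n)=0$ and $\Phi_n(0)=\Phi_0^n$.
The solutions $B^n=(\Phi_n)_*\om$ converge to a smooth solution with datum
$B_0$.
By Lemma \ref{lem:stab}, this solution is $B$.
\end{proof}

\begin{theorem}\label{thm:suff}
If $\om$ is Diophantine, then \eqref{EMHD} is locally well-posed near every
$B^*\in\cS_\om$.
\end{theorem}

\begin{proof}
Let $U$ be an open neighborhood as in Proposition \ref{prop:dio} (i).
By Proposition \ref{prop:exist} (i), $B^*$ has a smooth solution on some
interval $[0,T]$.
By Proposition \ref{prop:exist} (ii), the data in $U$ that have a smooth
solution on $[0,T]$ form an open set, and the solution map is continuous on it.
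Uniqueness follows from Lemma \ref{lem:stab}.
\end{proof}

\section{Non-existence}\label{sec:non}

Here $\om$ is again arbitrary.
For $T,M>0$, let $\cA(T,M)$ be the set of $B_0\in\cX_\om$ that have a solution
on $[0,T]$ with $\|B\|_{L^\infty_tH^{5/2}}\le M$.

\begin{lemma}\label{lem:closed}
The set $\cA(T,M)$ is closed in $\cX_\om$.
\end{lemma}

\begin{proof}
Solutions with this bound are uniformly Lipschitz in time with values in $L^2$.
By the Arzel\`a--Ascoli theorem and interpolation, any sequence of them has a
subsequence that converges in $C([0,T];H^2)$.
The limit solves the equation and obeys the same bound.
\end{proof}

The main step is the following statement.

\begin{theorem}\label{thm:nec}
Let $B_0\in\cR_\om$, $T,M>0$, and $m\in\mathbb N$.
There are data in $\cR_\om\setminus\cA(T,M)$ arbitrarily close to $B_0$ in
$C^m$.
\end{theorem}

\begin{proof}
\emph{Step 1: the adjoint equation.}
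Choose $u$ adapted to $B_0$, and let $\Theta_t$, $B^\sharp$, and $r$ be as in
\eqref{sharp}.
With $\Psi_0$ and $V$ from Definition \ref{def:ribbon}, put
\[
\Psi_t:=\Theta_t\circ\Psi_0,\qquad G:=D\Psi_t^TD\Psi_t .
\]
Then $\det D\Psi_t=1$ and $B^\sharp=(\Psi_t)_*V$ on the image of $\Psi_t$.

Let $\beta(t,\theta,\eta,z)$ be a smooth $\mathbb C^3$-valued function with
compact support in $|\eta|,|z|<a$.
Define $h(t)$ on $\T^3$ by $\Psi_t^*h=\beta$, extended by zero.
Let $B$ be a solution and $d=B-B^\sharp$.
In \eqref{deq}, we split $\curl d\times B$ into $\curl d\times B^\sharp$ and
$\curl d\times d=d\cdot\nabla d-\frac12\nabla|d|^2$.
Integration by parts gives
\begin{equation}\label{dual}
\begin{aligned}
\frac d{dt}\int d\cdot h
&=\int d\cdot\mathcal H+\int d\cdot(d\cdot\nabla\curl h)
-\int\curl(r\times B)\cdot h,\\
\mathcal H&:=\dt h+\curl h\times u+\curl(\curl h\times B^\sharp).
\end{aligned}
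\end{equation}
Put $Z:=\curl\beta$.
By \eqref{forms} and \eqref{Cartan}, $\Psi_t^*\mathcal H$ equals
$\dt\beta+G\curl(Z\times V)$ up to the gradient of a compactly supported
function.
Since $\dv d=0$, we obtain
\begin{equation}\label{Hbound}
\Big|\int d\cdot\mathcal H\Big|
\les\|d\|_{L^2}\,\|\dt\beta+G\curl(Z\times V)-\nabla\pi\|_{L^2}
\end{equation}
for any smooth $\pi$ with compact support in the coordinate patch.

\smallskip\noindent
\emph{Step 2: solve the averaged equation.}
Let $H(\theta)$ be the upper left $2\times2$ block of
$G_0(\theta):=G|_{t=\eta=z=0}$.
Put
\[
\Gamma:=\int_0^1H(\theta)^{-1}d\theta,\quad
J:=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad
S:=\begin{pmatrix}\mu_1&\mu_2/2\\ \mu_2/2&0\end{pmatrix},\quad
\Lambda:=z\pd_z+\frac12 .
\]
The real matrix $\mu_2\Gamma^{-1}J$ is skew with respect to the positive
definite form $\Gamma$.
It has $\Gamma$-orthogonal eigenvectors $e_\pm$ with eigenvalues $\pm ic$,
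where $c=|\mu_2|(\det\Gamma)^{-1/2}>0$.
Since $S$ is symmetric,
\[
\Gamma^{-1}Se_+=\sigma_1e_++\sigma_2e_-\qquad\text{with }\sigma_1\in\R .
\]

Fix $A>2$ with $\frac52A>3m+2$.
For a large parameter $n$, set
\[
R:=n^{1/4},\qquad L(t):=n^2e^{cnt},\qquad
T_n:=\frac{(A-2)\log n}{cn},\qquad\delta:=n^{-5A/2}.
\]
Thus $n^2\le L\le L(T_n)=n^A$ on $[0,T_n]$, and $T_n\to0$.
From now on $t\in[0,T_n]$, and constants are independent of $n$ and $t$.

We write $g=\cO(\lambda)$ if $g(t)$ is supported in
$\{|\eta|\le n^{-1/2},\ 1\le Lz\le2\}$ and, for all $i,j,k,l\ge0$,
\[
|\dt^i\pd_\theta^j\pd_\eta^k\pd_z^lg|
\les\lambda\,n^{1/4}L^{1/2}\,(nR)^i\,n^k\,(LR)^l .
\]
In that case $\|g(t)\|_{L^2}\les\lambda$ and $zg=\cO(\lambda/L)$.

Fix nonzero functions $\chi\in C_c^\infty((-1,1))$ and
$\phi\in C_c^\infty((1,2))$.
Define
\[
q:=e^{in(\eta-\sigma_1t)}\,n^{1/4}\chi(n^{1/2}\eta)\,
L^{1/2}(LR)^{-3}(Lz)^{iR}\phi(Lz),\qquad f:=\pd_z^3q .
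\]
Then $q=\cO((LR)^{-3})$ and $f=\cO(1)$.
We have $R^{-3}\pd_z^3(z^{iR}\phi)=z^{iR}\phi_R$, where
$\phi_R\to-iz^{-3}\phi$ in $C_c^\infty((1,2))$ as $R\to\infty$.
Hence $\|f\|_{L^2}$ converges to a positive constant, and
\begin{equation}\label{fprop}
\dt f=cn\Lambda f-in\sigma_1f,\qquad
\Lambda f=iRf+\cO(1),\qquad
\pd_\eta f=inf+\cO(n^{1/2}).
\end{equation}
Set
\[
p:=(e_++\varsigma e_-)\pd_z^2q,\qquad
\gamma^0:=\pd_zp=(e_++\varsigma e_-)f,\qquad
\varsigma:=-\frac{\sigma_2}{2cR}.
\]
By \eqref{fprop},
\begin{align*}
&\dt\gamma^0+in\Gamma^{-1}(S+\mu_2J\Lambda)\gamma^0\\
&\quad=(\dt f+in\sigma_1f-cn\Lambda f)e_+
+\big(in\sigma_2f+\varsigma(\dt f+cn\Lambda f)\big)e_-+\cO(n/R)\\
&\quad=in(\sigma_2+2\varsigma cR)fe_-+\cO(n/R)=\cO(n^{3/4}).
\end{align*}
Replacing $in$ by $\pd_\eta$ produces an error $\cO(n^{1/2}R)$.
Therefore
\begin{equation}\label{avg}
\Gamma\dt\gamma^0+(S+\mu_2J\Lambda)\pd_\eta\gamma^0=\cO(n^{3/4}).
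\end{equation}

\smallskip\noindent
\emph{Step 3: correct along the field lines.}
By the definition of $\Gamma$, there is a periodic matrix $E(\theta)$ with
$E'=\Gamma-H^{-1}$.
Put
\[
\gamma^1:=\kappa^{-1}J^{-1}E(\theta)\dt p=\cO(n/L),\qquad
\beta:=(\gamma^0+\gamma^1,0).
\]
For $\gamma=(\gamma_1,\gamma_2)$, we have
$\curl(\gamma,0)=(J\pd_z\gamma,\ \pd_\theta\gamma_2-\pd_\eta\gamma_1)$.
Since $\gamma^0$ is independent of $\theta$, the field $Z=(Z',Z_3)$ satisfies
\[
Z'=J\pd_z\gamma^0+\kappa^{-1}E\dt\gamma^0,\qquad
Z_3=-\pd_\eta\gamma_1^0+\cO(n^2/L).
\]
The two terms of $Z'$ are $\cO(LR)$ and $\cO(nR)$, and $Z_3=\cO(n)$.

We compute $\curl(Z\times V)=V\cdot\nabla Z-Z\cdot\nabla V$ from
\eqref{ribbon}, using $L\ge n^2$.
The part $z^2\widetilde V$ contributes $\cO(L^{-2}(LR)^2)=\cO(R^2)$.
The rest of $V$ contributes $\cO(n^2/L)$ to the third component.
Its contributions to the first two components are
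\begin{align*}
(\kappa+\mu_1z)\pd_\theta Z'&=E'\dt\gamma^0+\cO(nR/L),\\
\mu_2z\pd_\eta Z'&=\mu_2Jz\pd_z\pd_\eta\gamma^0+\cO(n^2R/L),\\
-Z_3(\mu_1,\mu_2)&=\big(S+\tfrac12\mu_2J\big)\pd_\eta\gamma^0+\cO(n^2/L).
\end{align*}
Adding these and using \eqref{avg}, we find
\begin{equation}\label{LZ}
\curl(Z\times V)=-\big(H^{-1}\dt\gamma^0,\,0\big)+\cO(n^{3/4}).
\end{equation}

This expression is $\cO(nR)$, and $|G-G_0|\les n^{-1/2}$ on its support.
Replacing $G$ by $G_0$ in \eqref{Hbound} thus costs $n^{3/4}$.
Moreover,
\[
G_0\big(H^{-1}\dt\gamma^0,0\big)
=\big(\dt\gamma^0,\ g(\theta)\cdot\dt\gamma^0\big)
\]
for a fixed smooth function $g$ with values in $\R^2$.
Choose $\pi:=-g\cdot\dt p=\cO(n/L)$.
Then $\nabla\pi=(0,0,-g\cdot\dt\gamma^0)+\cO(1)$.
Since $\dt\gamma^1=\cO(R)$, we conclude that
\begin{equation}\label{resid}
\|\dt\beta+G\curl(Z\times V)-\nabla\pi\|_{L^2}\les n^{3/4}.
\end{equation}
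We also have
\begin{equation}\label{hsize}
\|h\|_{L^2}\les1,\qquad
\|h\|_{C^2}\les n^{1/4}L^{1/2}(LR)^2\le n^{3/4}\delta^{-1}.
\end{equation}

\smallskip\noindent
\emph{Step 4: choose the datum.}
At $t=0$, let
\[
b^\flat:=\curl\big(J^{-1}\overline p,0\big)
=\big(\overline{\gamma^0},\ \cO(n/(LR))\big).
\]
Then $\int b^\flat\cdot\beta(0)=\|\gamma^0(0)\|_{L^2}^2+O(1/n)$.
We can therefore take for $b$ the real or the imaginary part of
$(\Psi_0)_*b^\flat$ in such a way that
\begin{equation}\label{bprop}
\Big|\int b\cdot h(0)\Big|\ge c_0>0,\qquad
\|b\|_{L^2}\les1,\qquad\|b\|_{C^m}\les n^{3m+2}.
\end{equation}
The field $b$ is a curl, and it vanishes near the ribbon $\{z=0\}$.
Hence $B_0+\delta b\in\cR_\om$.
By the choice of $A$, $\|\delta b\|_{C^m}\to0$ as $n\to\infty$.

\smallskip\noindent
\emph{Step 5: conclude.}
Suppose that $B_0+\delta b\in\cA(T,M)$ for arbitrarily large $n$.
Let $B$ be a corresponding solution, and put
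\[
d=B-B^\sharp,\qquad I(t)=\int d\cdot h .
\]
Since $r$ is flat and $T_n\les n^{-1}\log n$, we have
$\|r(t)\|_{C^1}\les\delta$ on $[0,T_n]$.
Lemma \ref{lem:stab} gives $\|d(t)\|_{L^2}\les\delta$ there.
By \eqref{dual}, \eqref{Hbound}, \eqref{resid}, and \eqref{hsize},
\begin{equation}\label{Idiff}
|I(T_n)-I(0)|\les T_n\big(\delta n^{3/4}+\delta^2n^{3/4}\delta^{-1}+\delta\big)
\les\delta\,n^{-1/4}\log n .
\end{equation}

At $t=T_n$, split $h=h^0+h^1$ according to $\gamma^0$ and $\gamma^1$.
We have $\|h^0\|_{L^2}\les1$.
Since $\gamma^0=(e_++\varsigma e_-)\pd_z^3q$, three integrations by parts give
$\|h^0\|_{H^{-3}}\les(LR)^{-3}$.
By interpolation,
\[
\|h^0\|_{H^{-5/2}}\les(LR)^{-5/2}=\delta R^{-5/2}.
\]
Also $\|h^1\|_{L^2}\les n/L\le1/n$.
As $\|d\|_{H^{5/2}}\les1$ and $\|d\|_{L^2}\les\delta$, it follows that
\[
|I(T_n)|\les\delta\,(R^{-5/2}+n^{-1}).
\]
Together with \eqref{Idiff}, this yields $I(0)=o(\delta)$.
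But $|I(0)|\ge c_0\delta$ by \eqref{bprop}.
This contradiction shows that $B_0+\delta b\notin\cA(T,M)$ for all large $n$.
\end{proof}

\begin{theorem}\label{thm:generic}
The data in $\overline{\cR_\om}$ that have no solution on any time interval form
a dense $G_\delta$ subset of $\overline{\cR_\om}$.
\end{theorem}

\begin{proof}
The space $\overline{\cR_\om}$ is completely metrizable, and the set in question
is
\[
\bigcap_{j,k\in\mathbb N}\big(\overline{\cR_\om}\setminus\cA(1/j,k)\big).
\]
Each set in this intersection is relatively open by Lemma \ref{lem:closed} and
dense by Theorem \ref{thm:nec}.
Baire's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:suff} gives (iii)$\implies$(i), and (i) contains (ii).
If $\om$ is not Diophantine, then $B^*\in\overline{\cR_\om}$ by
Proposition \ref{prop:dio} (ii).
By Theorem \ref{thm:generic}, every neighborhood of $B^*$ contains a datum
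without a solution, so (ii) fails.
\end{proof}

\appendix
\section{The ideal Hall-MHD system}\label{app}

We prove Theorem \ref{thm:Hall}.
Proposition \ref{prop:dio} involves only $B$ and is used unchanged.
Let $\mathbb P$ be the Leray projection, and let $K:=\curl(-\Delta)^{-1}$, with
$K=0$ on constants.

\smallskip\noindent
\emph{Step 1: approximate solutions and uniqueness.}
Let $(v_j,B_j)$ be the formal Taylor coefficients of \eqref{Hall}, with the
pressure eliminated by $\mathbb P$.
As in Lemma \ref{lem:Borel}, choose smooth divergence-free fields $v^\sharp$,
of mean zero, and $u$ whose Taylor coefficients are $v_j$ and $v_j-\curl B_j$.
On a compact set of data they can be chosen continuously.
With $B^\sharp=(\Theta_t)_*B_0$, the residuals
\[
r:=u-v^\sharp+\curl B^\sharp,\qquad
r':=\mathbb P\big(\dt v^\sharp+v^\sharp\cdot\nabla v^\sharp
-\curl B^\sharp\times B^\sharp\big)
\]
are flat.
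For a solution $(v,B)$, the differences $d=B-B^\sharp$ and $w=v-v^\sharp$
satisfy
\begin{align*}
\dt d&=\curl(u\times d)+\curl\big((w-\curl d)\times B\big)-\curl(r\times B),\\
\dt w&=\mathbb P\big(-v\cdot\nabla w-w\cdot\nabla v^\sharp
+\curl d\times B+\curl B^\sharp\times d\big)-r'.
\end{align*}
In the energy estimate, $\int(w\times B)\cdot\curl d$ cancels
$\int(\curl d\times B)\cdot w$.
Hence \eqref{stab} holds for the pair $(d,w)$, with $\int_0^t\|r'\|_{L^2}$ added
on the right and a constant that also depends on $v^\sharp$ and $B^\sharp$.
This gives uniqueness of smooth solutions as before.

\smallskip\noindent
\emph{Step 2: non-existence.}
Lemma \ref{lem:closed} holds with the same proof.
In the proof of Theorem \ref{thm:nec}, we keep $v_0$ fixed and perturb $B_0$ by
$\delta b$.
Then $\|d\|_{L^2}+\|w\|_{L^2}\les\delta$ on $[0,T_n]$.
Identity \eqref{dual} acquires the two terms
\[
\int(w\times d)\cdot\curl h,\qquad\int(w\times B^\sharp)\cdot\curl h .
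\]
The first is $O(\delta n^{3/4})$ by \eqref{hsize}.
Since $w=\curl Kw$, the second equals
\[
-\int Kw\cdot\curl(\curl h\times B^\sharp)
=-\int\Psi_t^*(Kw)\cdot\curl(Z\times V).
\]
Insert \eqref{LZ}, write $\dt\gamma^0=\pd_z\dt p$, and integrate by parts in
$z$.
This bounds the second term by
$C\|Kw\|_{H^1}(n/L+n^{3/4})\les\delta n^{3/4}$.
Thus \eqref{Idiff} remains valid, and so does the rest of the proof.
Baire's theorem in $\cX_0\times\overline{\cR_\om}$ gives the non-existence
assertion.

\smallskip\noindent
\emph{Step 3: reformulation for existence.}
Put $\Omega:=B+\curl v$.
Adding the curl of the first equation in \eqref{Hall} to the second shows that
$\Omega$ is transported by $v$.
For $\Phi\in\cW$ and $\Omega\in C^\infty(Q_T;\R^3)$, we therefore set
\begin{gather*}
v:=K(\Omega-\Phi_*\om),\\
\cE_1:=\cE(\Phi)-v\circ\Phi,\qquad
\cE_2:=\dt\Omega+v\cdot\nabla\Omega-\Omega\cdot\nabla v .
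\end{gather*}
Suppose that $\cE_1=\cE_2=0$ and $\Omega(0)\in\cX_\om$.
Then $\dv\Omega$ is transported by $v$, and so $\Omega(t)\in\cX_\om$.
Hence $\curl v=\Omega-\Phi_*\om$, and $(v,\Phi_*\om)$ solves \eqref{Hall}.

We repeat Lemma \ref{lem:pert} with flat corrections to a pair
$(\Phi^\sharp,\Omega^\sharp)$ and the map
\[
(A_1,A_2):=\big(\cE_1-(r_1+f_1)\circ\Phi,\ \ \cE_2-r_2-f_2\big).
\]
Here $f_1,f_2\in\cF$, while $r_1$ and $r_2$ are the values of
$\cE_1\circ\Phi^{-1}$ and $\cE_2$ at $(\Phi^\sharp,\Omega^\sharp)$.
As in \eqref{dA}, the derivative in the direction $(D\Phi\,X,\zeta)$ is
$(D\Phi\,h_1+(DA_1)X,\ h_2)$, where
\begin{equation}\label{linHall}
\begin{aligned}
h_1&=\cL X-D\Phi^{-1}(w\circ\Phi),\\
h_2&=\dt\zeta+v\cdot\nabla\zeta-\zeta\cdot\nabla v
+w\cdot\nabla\Omega-\Omega\cdot\nabla w,
\end{aligned}
\end{equation}
and $w=K(\zeta-\Phi_*D_\om X)$.
It remains to show that $(X,\zeta)\mapsto(h_1,h_2)$ is a bijection of $\cF^2$
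with a tame inverse.

\smallskip\noindent
\emph{Step 4: the linear system.}
For a given $w\in\cF$, solve \eqref{linHall} for $X$ by Lemma \ref{lem:inv} and
for $\zeta$ as a transport equation.
Write
\[
K(\zeta-\Phi_*D_\om X)=\mathcal Tw+w_0,
\]
where $\mathcal T$ is linear and $w_0$ is a tame linear function of
$(h_1,h_2)$.
We must solve $w=\mathcal Tw+w_0$.

Fix a large $m_0$, independent of $m$, and put
\[
\widetilde C_m:=1+|(\Phi-x,\Omega)|_{m+m_0},\qquad
[g]_t:=\|g\|_{m,t}+\widetilde C_m\|g\|_{0,t}.
\]
We work on a set where $\widetilde C_0$ is bounded and $\det D\Phi$ is bounded
below.
By the chain rule and interpolation as in \eqref{interp}, composition with
$\Phi^{\pm1}$ and multiplication by the coefficients above are bounded for
$[\,\cdot\,]_t$, uniformly in $t$.
The operators $K$ and $\nabla K$ commute with $\dt$ and are bounded as well.

Let $h_1=h_2=0$.
Then $b=D_\om X$ solves
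\[
\dt b+Pb=D_\om\big(D\Phi^{-1}(w\circ\Phi)\big),
\]
and the right-hand side involves only $w$ and $\nabla w$.
The same is true of the source in the transport equation for $\zeta$.
That equation also satisfies \eqref{tame}, with $\widetilde C_m$ in place of
$C_m$, since its commutators lose no derivative.
Consequently,
\[
[(\mathcal Tw,\nabla\mathcal Tw)]_t^2
\les[\zeta]_t^2+[b]_t^2
\les\int_0^t[(w,\nabla w)]_{t'}^2\,dt'.
\]
By iteration, $\mathcal T^j$ has norm at most $(C^jT^j/j!)^{1/2}$ for
$w\mapsto[(w,\nabla w)]_T$.
Thus $w=\sum_j\mathcal T^jw_0$ is the unique solution, and
\[
[(w,\nabla w)]_T\les[(w_0,\nabla w_0)]_T .
\]
This is a tame estimate for $w$, and hence for $(X,\zeta)$.
As in Lemma \ref{lem:inv}, the inverse is smooth tame, and Theorem \ref{thm:NM}
applies.

Finally, take $\Phi^\sharp=\Theta_t\circ\Phi_0$ and
$\Omega^\sharp=B^\sharp+\curl v^\sharp$ from Step 1.
Then $r_1$ and $r_2$ are flat.
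The proof of Proposition \ref{prop:exist} now applies with
$f_i=-\chi(t/\tau)r_i$ in part (i), and with $f_i=-r_i$ in part (ii).
In part (ii), $v_n^\sharp$ is corrected by a flat field, as $u_n$ was, so that
it converges to the given velocity.
The proof of Theorem \ref{thm:suff} then gives local well-posedness for
Diophantine $\om$.
This completes the proof of Theorem \ref{thm:Hall}. \qed

\end{document}
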